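\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture}{Conjecture}

\newcommand\R{{\mathbb R}}
\newcommand\Len{\operatorname{Len}}
\newcommand\setm{\smallsetminus}
\newcommand\eps{\varepsilon}

\title{The Shortest Knot Is a Trefoil}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every nontrivial knot has ropelength more than $32.4$, and
that every nontrivial knot other than a trefoil has ropelength more than
$34.1$. Trefoils of ropelength less than $32.75$ are known. Thus the trefoil
is strictly shorter than every other nontrivial knot type, and its ropelength
is determined to within $1.1\%$.
\end{abstract}

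\section*{Introduction}

Which knot can be tied with the least rope? The amount of rope is measured
by \emph{ropelength}: we divide the length of a curve by its
\emph{thickness}, the greatest radius at which its normal tube is embedded.
Cantarella, Kusner and Sullivan~\cite{CKS} showed that every tame knot type
has a ropelength minimizer, and that a nontrivial knot has ropelength at
least $4\pi+2\pi\sqrt2\approx21.45$. Diao~\cite{Diao} raised this bound
to~$24$, and Denne, Diao and Sullivan~\cite{DDS} raised it to $31.32$ by
using quadrisecants. Klotz~\cite{Klotz} reports that the present record is
$31.512$, obtained by Schoen in 2026; we know that work only through his
report.

In the other direction, computer constructions give trefoils of ropelength
less than $32.75$~\cite{BPPR,ACPR}, while the best known figure-eight knots
have ropelength about $42.09$~\cite{ACPR}. So the trefoil has long been
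expected to be the shortest knot. As far as we know this has not been proved,
since the lower bounds available for knots like the figure-eight were below
the length of the trefoil.

We prove that a nontrivial knot of ropelength at most $34.1$ is a left- or
right-handed trefoil (Theorem~\ref{thm:trefoil}), and that every nontrivial
knot has ropelength more than $32.4$ (Theorem~\ref{thm:main}). Together with
the known upper bound, these identify the shortest knot type and place its
ropelength between $32.4$ and $32.75$ (Corollary~\ref{cor:main}). We do not
find the exact value.

Like~\cite{DDS}, we start from the essential alternating quadrisecant found
by Denne~\cite{Denne}. We show that in a short knot its two middle points are
vertices of a \emph{linked triangle}: three points of the knot, each
encircled by the arc joining the other two (Theorem~\ref{thm:exist}). Each
of these arcs must stay close to the point it encircles, and this lets us
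compute the knot group. We then find a plane meeting the knot in the
quadrisecant and two further points. The shortest arcs through these six
points would cross each other in that plane, and the final bound comes from
the cost of lifting them apart.

All numerical constants in the proofs are values of elementary functions,
and can be checked on a calculator.

\section{Arcs Seen from a Point}

Throughout, $K$ is an oriented nontrivial knot, scaled to have
thickness~$\frac12$, so that the rope has unit \emph{diameter}. Such a curve
is $C^{1,1}$~\cite{CKS}. We write $L$ for its length; \emph{its ropelength
is~$2L$}. The arc of $K$ from $p$ to $q$ is $\gamma_{pq}$, with
length~$\ell_{pq}$. The straight segment is $[p,q]$, and $B(p)$ is the open
unit ball about~$p$. The \emph{angular length} of an arc, seen from a point
$p$ not on it, is the length of its radial projection to $\partial B(p)$.

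\begin{lemma}[{\cite[Lemmas 3.1 and 3.3]{DDS}}]\label{lem:thick}
Let $p,q\in K$.
\begin{enumerate}
\item[(a)] The ball $B(p)$ meets $K$ in a single unknotted arc.
\item[(b)] If $|p-q|<1$, then $p$ and $q$ are joined by an arc of $K$ of
length less than $\pi/2$.
\item[(c)] An arc of $K$ not containing $p$ is at least as long as its
angular length seen from~$p$.
\end{enumerate}
\end{lemma}

By (a), an arc of $K$ which misses $p$ and has both ends outside $B(p)$ lies
entirely outside $B(p)$. For such arcs we can improve on (c). For $R\ge1$ and
$0\le\tau\le\pi/2$, set
\[
 F_\tau(R):=\max_{0\le\sigma\le\tau}(R\sin\sigma-\sigma),\qquad
 F:=F_{\pi/2},\qquad G:=F_{\pi/6}.
\]
These functions are convex and vanish at $R=1$. We have
\[
 F(R)=\sqrt{R^2-1}-\arccos(1/R),\qquad F'(R)=\sqrt{1-R^{-2}},\qquad
 F_\tau'=\min(F',\sin\tau).
\]
In particular $F_{\pi/3}=F$ on $[1,2]$, and $2G\ge F$ everywhere. The next
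lemma is a variant of the estimates in~\cite[\S4]{DDS}.

\begin{lemma}\label{lem:radial}
Suppose a rectifiable arc $\gamma$ avoids $B(z)$, has angular length
$\vartheta$ seen from $z$, and has its ends at distances $R_0$ and $R_1$
from~$z$.
\begin{enumerate}
\item[(a)] We have $\Len(\gamma)\ge\vartheta+|F(R_0)-F(R_1)|$.
\item[(b)] If $\tau_0,\tau_1\in[0,\pi/2]$ and $\tau_0+\tau_1\le\vartheta$,
then $\Len(\gamma)\ge\vartheta+F_{\tau_0}(R_0)+F_{\tau_1}(R_1)$.
\item[(c)] Suppose $\gamma$ runs from $p$ to $q$ and also avoids $B(z')$,
where $p,z,z',q$ lie in this order on a line (possibly with $z=z'$). Then
\[ \Len(\gamma)\ge\pi+|z-z'|+F(|p-z|)+F(|q-z'|). \]
\end{enumerate}
\end{lemma}

\begin{proof}
Unroll the cone over $\gamma$ from $z$. This gives a plane curve
$Re^{i\theta}$ of the same length, with $R\ge1$ and with $\theta$
nondecreasing from $0$ to~$\vartheta$. By Cauchy--Schwarz,
$ds\ge d\theta+F'(R)\,|dR|$, which gives~(a).

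For (b), choose $\sigma_i\in[0,\tau_i]$, and let $\hat\theta$ be the number
in $[\sigma_0,\vartheta-\sigma_1]$ nearest to~$\theta$. Pair the velocity
with the unit vector $ie^{i\hat\theta}$ and integrate by parts:
\[
 \Len(\gamma)\ge R_0\sin\sigma_0+R_1\sin\sigma_1+\int R\,d\hat\theta
 \ge R_0\sin\sigma_0+R_1\sin\sigma_1+\vartheta-\sigma_0-\sigma_1 .
\]

For (c), take the planes through $z$ and $z'$ normal to the line. Cut
$\gamma$ where it first meets the former and where it last meets the latter.
The middle piece has length at least $|z-z'|$. The outer pieces have angular
length at least $\pi/2$, seen from $z$ and $z'$ respectively, so (b) applies
to them.
\end{proof}

\section{Essential Arcs and Quadrisecants}\label{sec:quad}

Following Kuperberg~\cite{Kup} and~\cite{DDS}, we call $\gamma_{pq}$
\emph{essential} if $\gamma_{pq}\cup[p,q]$ bounds no singular disk whose
interior avoids~$K$. (When the interior of $[p,q]$ meets $K$, we ask that
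this hold for some arbitrarily small perturbations of the segment.) The
secant $pq$ is essential if both $\gamma_{pq}$ and $\gamma_{qp}$ are. We use
these notions only through the following known results.

\begin{proposition}\label{prop:ess}
For a nontrivial knot $K$ of thickness $\frac12$, the following hold.
\begin{enumerate}
\item[(a)] Being essential is a closed condition on pairs of distinct points.
Essential arcs have length at least $\pi$, and essential secants have length
at least~$1$ \textup{\cite[\S6 and Lemma~8.1]{DDS}}.
\item[(b)] If the secant $pq$ is essential and $|p-q|\le2$, then
$\ell_{pq}\ge2\pi-2\arcsin(|p-q|/2)$
\textup{(\cite[\S8]{DDS}, \cite[Thm.~3.2]{DS})}.
\item[(c)] If $\gamma_{pq}$ is essential and is a limit of inessential arcs,
then the interior of $[p,q]$ contains a point $x\in K$ for which the secants
$px$ and $xq$ are essential \textup{\cite[Thm.~7.1]{DDS}}.
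\item[(d)] There are points $a,b,c,d\in K$, lying in this order on a line and
in the order $a,c,b,d$ around $K$, for which the secant $bc$ is essential
\textup{(\cite{Denne}; see also \cite{DDS})}.
\end{enumerate}
\end{proposition}

The bound in (b) has derivative at most $-1$ with respect to $|p-q|$, while
$0\le F'<1$. So (a) and (b) give
\begin{equation}\label{eq:ess}
 \ell_{pq}+F(|p-q|)\ge\pi+F(2)\qquad\text{for every essential secant $pq$},
\end{equation}
where $F(2)=\sqrt3-\pi/3\approx0.68485$.

We fix $a,b,c,d$ as in (d), and orient $K$ so that it consists of the arcs
\[
 \gamma_{ac},\qquad M:=\gamma_{cb},\qquad\gamma_{bd},\qquad O:=\gamma_{da}.
\]
Reversing both the line and the knot is a symmetry of this situation,
exchanging $a$ with $d$ and $b$ with~$c$. Each of the four arcs has length at
least~$\pi$: the arc $M$ is essential, and each of the others has angular
length at least $\pi$ seen from $b$ or~$c$. By Lemma~\ref{lem:thick}(b), the
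distance between $\gamma_{ac}$ and $\gamma_{bd}$ is at least~$1$, and so is
the distance between $M$ and~$O$. In particular, $a,b,c,d$ are at least unit
distance apart. Writing $s:=|b-c|$, Lemma~\ref{lem:radial}(c) gives
\begin{equation}\label{eq:O}
 \Len(O)\ge\pi+s\ge\pi+1 .
\end{equation}

\section{Linked Triangles}

Three distinct points $p_1,p_2,p_3$ cut $K$ into three arcs. Let $\Gamma_k$
be the one not containing~$p_k$, and let $\theta_k$ be the angle of the
(possibly degenerate) triangle at~$p_k$. We call the triangle \emph{linked}
if each $\Gamma_k$ has angular length at least $2\pi-\theta_k$ seen
from~$p_k$. The picture to keep in mind is a unit equilateral triangle, with
each $\Gamma_k$ going the long way around the unit circle about~$p_k$. These
three arcs form a trefoil diagram of length~$5\pi$.

In a linked triangle each $\Gamma_k$ has length at least~$\pi$. Hence any
path along $K$ from $p_k$ to $\Gamma_k$ has length at least $\pi$, and
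$\Gamma_k$ avoids~$B(p_k)$.

\begin{proposition}\label{prop:triangle}
If $K$ has a linked triangle with side lengths $\rho_1,\rho_2,\rho_3$, then
\[
 L\ge5\pi+2\sum_k F(\rho_k),\qquad\text{and}\qquad
 L\ge5\pi+2F(|y-p_k|)\quad\text{for every $y\in\Gamma_k$}.
\]
\end{proposition}

\begin{proof}
The three angular lengths add up to at least $5\pi$, and each is at
least~$\pi$. Lemma~\ref{lem:radial}(b) gives the first inequality.

For the second, say $k=3$, and cut $\Gamma_3$ at~$y$. One piece, say the one
ending at~$p_2$, has angular length at least $\pi/2$, so its length exceeds
its angular length by at least $F(|y-p_3|)$. For the other piece, the excess
is at least $F(|y-p_3|)-F(|p_1-p_3|)$ by Lemma~\ref{lem:radial}(a). For
$\Gamma_1$ it is at least $F(|p_1-p_3|)$. Now add.
\end{proof}

For any $x\in O$, the arc $\gamma_{xc}$ passes through~$a$, so its angular
length seen from $b$ is at least $\angle xba+\pi=2\pi-\angle xbc$. The
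corresponding statement holds for $\gamma_{bx}$ seen from~$c$. Therefore:
\begin{equation}\label{eq:criterion}
 \text{if $M$ has angular length at least $2\pi-\angle bxc$ from $x\in O$,
 then $bcx$ is linked.}
\end{equation}

\begin{theorem}\label{thm:exist}
If $L\le17.05$, there is a point $x\in O$ for which the triangle $bcx$ is
linked.
\end{theorem}

\begin{proof}
Let $p$ precede $q$ on~$M$. We say that $x\in K$ \emph{pierces} $[p,q]$ if it
lies on this segment and the secants $px$ and $xq$ are essential. If some
$x\in O$ pierces, then $M$ has angular length at least
$\angle cxp+\pi+\angle qxb\ge2\pi-\angle bxc$ from $x$, and we are done
by~\eqref{eq:criterion}. We examine the other possibilities in three steps.
Note that if $x\notin\gamma_{pq}$ pierces $[p,q]$, then \eqref{eq:ess} and
Lemma~\ref{lem:radial}(c) give
\begin{equation}\label{eq:two}
 \ell_{xp}+\ell_{pq}\ge2\pi+F(2).
\end{equation}

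\emph{Step 1: no point of $M$ pierces.}
Suppose $x\in M$ pierces $[p,q]$, and consider the closed curve $M\cup[b,c]$.
If $x\in\gamma_{pq}$, its length is at least
$\ell_{px}+\ell_{xq}+|p-q|\ge2\pi+2$. If $x$ precedes~$p$, its length is at
least $\ell_{xp}+\ell_{pq}+|q-x|\ge2\pi+F(2)+1$. The case where $x$ follows
$q$ is symmetric. By~\eqref{eq:O},
\[ L\ge3\pi+s+\Len(M)\ge5\pi+1+F(2)>17.3, \]
a contradiction.

\emph{Step 2: no point of $\gamma_{ac}$ pierces a segment $[c,q]$.}
If $x$ is such a point, then Lemma~\ref{lem:thick}(c) gives
\[
 \ell_{ax}\ge\angle abx=\pi-\angle xbc\ge\angle bxc,\qquad
 \ell_{qb}\ge\angle qxb=\pi-\angle bxc .
\]
Adding \eqref{eq:two}, \eqref{eq:O} and $\ell_{bd}\ge\pi$, we again get
$L\ge5\pi+1+F(2)$. By symmetry, no point of $\gamma_{bd}$ pierces a
segment~$[p,b]$.

\emph{Step 3: no segment $[p,q]$ is pierced both by $x\in\gamma_{ac}$ and by
$x'\in\gamma_{bd}$.}
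Suppose one is. Put $e:=|x-x'|\ge1$, $\alpha:=\angle abx$ and
$\alpha':=\angle dcx'$, so that $\ell_{ax}\ge\alpha$ and
$\ell_{x'd}\ge\alpha'$.

First let the order along the segment be $p,x,x',q$. Then \eqref{eq:ess} and
Lemma~\ref{lem:radial}(c) give
$\ell_{xp}+\ell_{pq}+\ell_{qx'}\ge3\pi+2F(2)+e$. Also
$e+\alpha+\alpha'\ge1+\pi/2$. This is clear unless both angles are acute, and
in that case projection to the quadrisecant gives
$e\ge1+\cos\alpha+\cos\alpha'$, so that $e+\alpha+\alpha'\ge3$.
With~\eqref{eq:O} we obtain $L\ge9\pi/2+2+2F(2)>17.5$.

Now let the order be $p,x',x,q$. Put $\beta:=\angle cx'p$ and
$\beta':=\angle bxq$. The arc $\gamma_{xp}$ has angular length at least $\pi$
seen from~$x'$. Cutting $\gamma_{ap}$ at $x$ or at $c$, we thus get
$\ell_{ap}\ge\pi+\max(\alpha,\beta)$. Likewise
$\ell_{qd}\ge\pi+\max(\alpha',\beta')$. But $\alpha,\alpha',\beta,\beta'$ are
the exterior angles of the closed quadrilateral $bcx'x$, so by Fenchel's
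theorem their sum is at least~$2\pi$. Hence $\ell_{ap}+\ell_{qd}\ge3\pi$.
Since $\gamma_{pq}$ and $O$ each have length at least $\pi+1$, we get
$L\ge5\pi+2>17.7$. This completes Step~3.

\smallskip
The pairs $(p,q)$ with $p\le q$ on $M$ form a closed triangular disk. Let $E$
be the set of pairs whose segment is pierced by a point of~$\gamma_{ac}$, and
let $E'$ be the corresponding set for~$\gamma_{bd}$. By
Proposition~\ref{prop:ess}(a), these sets are compact and miss the diagonal
side $p=q$. By Step~2, $E$ misses the side $p=c$ and $E'$ misses the side
$q=b$. So neither contains $(c,c)$ or $(c,b)$, and neither separates these
two corners. By Step~3 the sets are disjoint, so their union does not
separate the corners either (this is the Phragm\'en--Brouwer property of the
disk).

Take a path from $(c,c)$ to $(c,b)$ avoiding $E\cup E'$. Short arcs are
inessential and $M$ is essential, so there is a first essential arc
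$\gamma_{pq}$ along the path. By Proposition~\ref{prop:ess}(c), some $x$
pierces~$[p,q]$. This point is not on $\gamma_{ac}$, $\gamma_{bd}$ or~$M$, so
it is on~$O$.
\end{proof}

\section{The Knot Type of a Short Knot}\label{sec:type}

In this section we assume $L\le17.05$ and fix a linked triangle $p_1p_2p_3$.
Since $5\pi+2F(2)>17.07$, Proposition~\ref{prop:triangle} shows that
$|y-p_k|<2$ for every $y\in\Gamma_k$. Thus the \emph{lens}
$B(p_k)\cap B(y)$ contains the midpoint $z_y:=(p_k+y)/2$; the index $k$ will
be clear from context. The lens is disjoint from~$K$, for otherwise
Lemma~\ref{lem:thick}(b) would give a path along $K$ from $p_k$ to $y$ of
length less than~$\pi$.

The three balls $B(p_k)$ have a common point~$o$. Indeed, the sides of the
triangle are shorter than~$2$, so otherwise it would be acute with
circumradius at least~$1$. Its two largest angles would be at least $\pi/3$
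and $\pi/4$, and the opposite sides at least $\sqrt3$ and~$\sqrt2$. But
$5\pi+2F(\sqrt3)+2F(\sqrt2)>17.054$.

Let $X:=\R^3\setm K$, and for $y\in K$ let $U_y:=B(y)\setm K$. By
Lemma~\ref{lem:thick}(a), the fundamental group of $U_y$ is infinite cyclic.
It is generated by any loop having linking number $1$ with~$K$; we call such
a loop a \emph{meridian at~$y$}. Let $\mu_k\in\pi_1(X,o)$ be the class of a
meridian at $p_k$ based at~$o$.

Suppose $\Gamma_k$ runs from $p_i$ to~$p_j$. Let $\lambda_k$ be the loop
which goes straight from $o$ to~$z_{p_i}$, follows $z_y$ as $y$
traverses~$\Gamma_k$, and returns straight from $z_{p_j}$ to~$o$. It lies in
$U_{p_k}$, so it represents $\mu_k^{n_k}$, where $n_k$ is its linking number
with~$K$.

\begin{lemma}\label{lem:relations}
We have $\mu_i=\mu_k^{n_k}\mu_j\mu_k^{-n_k}$. Moreover, a meridian at
$y\in\Gamma_k$, based in the lens $B(p_k)\cap B(y)$ and joined to $o$ by a
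path in $U_{p_k}$, represents a conjugate of $\mu_i$ by a power of~$\mu_k$.
\end{lemma}

\begin{proof}
Let $\nu(y)$ be the class of a meridian at $y$, based at $z_y$ and joined to
$o$ by the initial part of~$\lambda_k$. For $y'$ near $y$, this meridian and
the short piece of $\lambda_k$ from $z_y$ to $z_{y'}$ both lie in~$U_{y'}$.
So $\nu$ is locally constant, hence constant. Since
$[o,z_{p_i}]\subset U_{p_i}$, we have $\nu(p_i)=\mu_i$. In the same way
$\nu(p_j)=\mu_k^{n_k}\mu_j\mu_k^{-n_k}$.

For the last statement, move the base point to $z_y$ within the lens, which
lies in both $U_y$ and~$U_{p_k}$. The resulting class is $\nu(y)$ conjugated
by a loop in~$U_{p_k}$.
\end{proof}

\begin{lemma}\label{lem:generate}
The elements $\mu_1,\mu_2,\mu_3$ generate $\pi_1(X,o)$.
\end{lemma}

\begin{proof}
Let $H$ be the subgroup they generate, and let
$X_t:=\{z\in X:|z-o|<t\}$. Call $t$ \emph{good} if every loop in $X_t$ based
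at $o$ represents an element of~$H$. Small $t>0$ are good, and by compactness
of loops an increasing limit of good numbers is good. So it suffices to show
that if $t$ is good, then so is some larger number. We will use the fact that
a convex open set remains path connected when the $C^1$ curve $K$ is removed.

For each $w$ on the sphere $|w-o|=t$ we define an open ball $V_w$ about~$w$.
If $w\in K$ we take $V_w:=B(w)$, and otherwise we take any ball disjoint
from~$K$. We claim that loops in $X_t\cup(V_w\setm K)$ represent elements
of~$H$. The intersection $X_t\cap V_w$ is path connected, so by van Kampen's
theorem there is nothing to check unless $w$ lies on some~$\Gamma_k$. In that
case we need only show that one meridian at $w$, based in $X_t$ and joined to
$o$ within~$X_t$, represents an element of~$H$.

The lens $B(p_k)\cap B(w)$ contains a point $z$ of $X_t$. If $t<1$ we take
$z=o$. If $t\ge1$ we take $z=z_w$, which lies in $X_t$ because
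$|p_k-o|<1\le t$. Join $o$ to $z$ within $X_t\cap B(p_k)$. The claim now
follows from Lemma~\ref{lem:relations}.

Choose $\delta>0$ so that every ball of radius $3\delta$, centered within
$\delta$ of the sphere, lies in some~$V_w$. Cut a given loop in
$X_{t+\delta}$ into pieces of diameter less than~$\delta$. Join each division
point outside $X_t$ to $X_t$ by a path in $X$ staying within $2\delta$ of
that point. Each piece, extended by these paths, has its ends in $X_t$ and
lies either in $X_t$ or in a single~$V_w$. Since $X_t$ is path connected, the
loop is a product of loops covered by the claim. Thus $t+\delta$ is good.
\end{proof}

We now use a theorem of Boileau and Zimmermann~\cite{BZ}: a nontrivial knot
whose group is generated by two meridians is a two-bridge knot. We also
recall two standard facts about two-bridge knots. The quotient of the knot
group by the squares of the meridians is dihedral of order $2\Delta$, where
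$\Delta\ge3$ is the determinant; and $\Delta=3$ only for the two trefoils.

\begin{theorem}\label{thm:trefoil}
A nontrivial knot of ropelength at most $34.1$ is a trefoil. For any linked
triangle on such a knot, the linking numbers $n_k$ are odd.
\end{theorem}

\begin{proof}
Here $L\le17.05$, so a linked triangle exists by Theorem~\ref{thm:exist}. By
Lemmas~\ref{lem:relations} and~\ref{lem:generate}, the knot group is
generated by $\mu_1$ and~$\mu_2$, so $K$ is a two-bridge knot. Pass to the
dihedral quotient, in which each $\mu_k^2=1$. If some $n_k$ were even, we
would have $\mu_i=\mu_j$ there. Another of the relations would then make all
three generators equal, and the quotient would have order at most~$2$. So
each $n_k$ is odd, and $\mu_1\mu_2\mu_1=\mu_3=\mu_2\mu_1\mu_2$. The quotient
therefore has order at most~$6$, and $\Delta=3$.
\end{proof}

\section{Finding a Point on the Bisector}

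We turn to the lower bound for trefoils, and assume in this section that
$L\le16.2$. Thus $L-5\pi<0.4921$. Since $2F(1.46)>0.4949$ and
$4F(1.28)>0.499$, Proposition~\ref{prop:triangle} and the convexity of $F$
show that in any linked triangle
\begin{equation}\label{eq:apriori}
 |y-p_k|<1.46\ \text{ for all $y\in\Gamma_k$},\qquad
 \text{and any two sides add up to less than $2.56$}.
\end{equation}
In particular the sides lie in $[1,1.46)$, so the triangle is nondegenerate.

\begin{proposition}\label{prop:bisector}
If $L\le16.2$, there are points $x\in O$ and $y\in M$ such that $bcx$ is a
linked triangle and $y$ lies on the extension, beyond $x$, of its internal
angle bisector at~$x$.
\end{proposition}

\begin{proof}
Let $\hat O$ be the union of $O$ with the two rays of the quadrisecant line
that leave $a$ and $d$ in the directions away from~$[b,c]$. We regard it as a
closed curve through infinity. It avoids $B(b)\cup B(c)$, which
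contains~$[b,c]$. We first show that $M\cup[b,c]$ has odd linking number
with~$\hat O$.

Take a linked triangle $bcx_0$ from Theorem~\ref{thm:exist}. We claim that
the two rays miss $B(x_0)$ and every segment $[x_0,y]$ with $y\in M$. Use
coordinates in which $b=0$, $c=(s,0,0)$ and $a=(-r,0,0)$, where $r\ge1$. The
first coordinate of $x_0$ is
\[
 \xi=\frac{|x_0-b|^2+s^2-|x_0-c|^2}{2s}>-0.1 .
\]
So $a$ is the point of its ray nearest to $x_0$, and
$|x_0-a|^2=|x_0|^2+r^2+2r\xi\ge1.8$. Suppose $[x_0,y]$ met this ray. Then the
components of $y-a$ along the line and perpendicular to it would both be
nonpositive multiples of those of $x_0-a$. This would give
$|x_0-y|^2\ge|x_0-a|^2+|y-a|^2\ge2.8$, contrary to~\eqref{eq:apriori}. The
ray from $d$ is treated symmetrically, and the claim follows.

Let $\lambda\subset B(x_0)$ be the loop of Section~\ref{sec:type} belonging
to the vertex~$x_0$. The single arc $K\cap B(x_0)$ contains neither $a$
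nor~$d$, so it equals $\hat O\cap B(x_0)$. Hence $\lambda$ has the same
linking number with $\hat O$ as with~$K$, and this is odd by
Theorem~\ref{thm:trefoil}. Slide each midpoint $z_y$ straight to~$y$. This
avoids the rays by the claim, and avoids $O$ because $[z_y,y]\subset B(y)$.
The result is $M$ followed by a path from $b$ to $c$ in the simply connected
set $B(b)\cup B(c)$, where we can straighten it to~$[b,c]$. So
$M\cup[b,c]$ has odd linking number with~$\hat O$.

Now draw from each $x\in O$ the ray in the direction
\[ \frac{x-b}{|x-b|}+\frac{x-c}{|x-c|}, \]
which is nonzero since $x\notin[b,c]$. These rays sweep out a singular
surface with boundary~$\hat O$, which must meet $M\cup[b,c]$. None of them
meets~$[b,c]$, so the ray from some $x$ contains a point $y\in M$. Seen
from~$x$, the angular length of $M$ is at least
$\angle cxy+\angle yxb=2\pi-\angle bxc$. Thus $bcx$ is linked
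by~\eqref{eq:criterion}.
\end{proof}

\section{The Cost of a Crossing}

Two arcs which would cross in a plane can avoid each other by rotating out
of it in opposite directions. We need three elementary estimates for this
situation. The first bounds the cost of rotating, the second says how much
rotation is needed, and the third controls the dependence on the shape of
the triangle.

Given an axis and two points $P$, $Q$ not on it, let $\chi(P,Q)$ be the
smaller of $\pi/2$ and the dihedral angle between $P$ and $Q$ about the axis.
This satisfies the triangle inequality. For $0<m<1$ and $0\le\omega<\pi/2$,
set
\[
 D_m(\omega):=\int_0^\omega\Bigl(1-\sqrt{\max(0,\,1-m^2\sec^2t)}\Bigr)\,dt .
\]
For $\cos\omega\ge m$ this equals
\[
 \omega-\arcsin\frac{\sin\omega}{\sqrt{1-m^2}}
 +m\arcsin\frac{m\tan\omega}{\sqrt{1-m^2}},
\]
and for larger $\omega$ it equals $\omega-\frac\pi2(1-m)$. We write
$D:=D_{0.36}$. With errors less than $10^{-5}$,
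\begin{equation}\label{eq:values}
 D(\pi/6)\approx0.03887,\qquad D(\pi/3)\approx0.12100,\qquad
 D_{0.18}(\pi/3)\approx0.02853 .
\end{equation}
The first estimate is the calibration behind Clairaut's relation for
geodesics.

\begin{lemma}\label{lem:sphere}
On the unit sphere, let $P$ lie on the equator and $Q$ at latitude
$\pm\omega$. Then their spherical distance is at least
$\omega+m\chi(P,Q)-D_m(\omega)$, where $\chi$ refers to the polar axis.
\end{lemma}

\begin{proof}
If the longitudes differ by $\phi\in[0,\pi]$, the distance is
$\arccos(\cos\omega\cos\phi)$. This increases with $\phi$, so we may assume
$\phi\le\pi/2$. It is then nondecreasing in $\omega$, while
$\omega-D_m(\omega)$ is constant once $\cos\omega\le m$. So we may also
assume $\cos\omega\ge m$. Along the geodesic the latitude $t$ is monotone,
and Cauchy--Schwarz gives
\[
 ds=\sqrt{dt^2+\cos^2t\,d\phi^2}\ge\sqrt{1-m^2\sec^2t}\;|dt|+m\,|d\phi| .
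\]
Integrating proves the lemma.
\end{proof}

In the next two lemmas we put $\kappa(\eps):=0.089\,\eps+0.38\,\eps^2$.

\begin{lemma}\label{lem:strut}
Let $p,p',P,N$ be points with $\angle p'pP=\pi/2$, $\angle pp'N=\pi/6$ and
$|P-N|\ge1$. Suppose that $\rho:=|p-p'|$, $R:=|P-p|$ and $R':=|N-p'|$ all lie
in $[1,1.46]$. Then, with respect to the axis $pp'$,
\[
 0.18\,\chi(P,N)+2G(R)+F\bigl(\max(\rho,R')\bigr)\ge0.23159+\kappa(\rho-1).
\]
\end{lemma}

\begin{proof}
Write $R=1+\delta$, $\max(\rho,R')=1+\eps$ and $u:=2-\sqrt3$. If $\phi$ is
the dihedral angle between $P$ and $N$, then
\[
 1\le|P-N|^2=R^2+(R'-\rho)^2+u\rho R'-RR'\cos\phi .
\]
Hence
\[
 \cos\phi\le R-\frac{1-u}R+u\eps+\eps^2\le u+h,\qquad\text{where }
 h:=\sqrt3\,\delta+u\eps+\eps^2 .
\]
We claim that $\chi(P,N)\ge\arccos u-1.038\,h-1.008\,h^2$. The right side is
negative for $h\ge1-u$. For smaller $h$, note that the Taylor coefficients of
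$\arcsin$ at $u$ are positive, and that the linear one is less than $1.038$.
So $(\arcsin(u+h)-\arcsin u-1.038\,h)/h^2$ increases with $h$; at $h=1-u$ it
is less than $1.008$. This proves the claim. Since
$h^2\le6\delta^2+2(0.728\,\eps)^2$, we get
\begin{equation}\label{eq:chi}
 0.18\,\chi(P,N)\ge0.23391-0.324\,\delta-1.09\,\delta^2
 -0.051\,\eps-0.38\,\eps^2 .
\end{equation}
The lemma follows from \eqref{eq:chi} and the inequalities
\begin{align*}
 G(1+t)-0.162\,t-0.545\,t^2&\ge-0.00086,\\
 F(1+t)-0.14\,t-0.76\,t^2&\ge-0.0006,
\end{align*}
which we now verify for $0\le t\le0.46$.

The ratio $F'(1+t)/\sqrt t$ is decreasing, hence so is $F(1+t)/t^{3/2}$.
Evaluating at $t=0.02$, we find $G(1+t)=F(1+t)\ge0.934\,t^{3/2}$ for
$t\le0.02$. In that range the two left sides are thus at least
$0.8569\,t^{3/2}-0.162\,t$ and $0.8265\,t^{3/2}-0.14\,t$. The minimum of
$At^{3/2}-Ct$ is $-4C^3/(27A^2)$, which gives the stated bounds.

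On $[0.02,0.46]$, each left side has a concave derivative which is positive
at $0.02$. So its minimum there is at an endpoint. At $t=0.46$ the two left
sides exceed $0.016$ and $0.022$.
\end{proof}

\begin{lemma}\label{lem:shape}
Let $bcx$ be a triangle with angles $\theta_b,\theta_c,\theta_x$ and sides
$\rho_b:=|x-b|$, $\rho_c:=|x-c|$ and $s=|b-c|$. Suppose each side is at least
$1$ and any two add up to less than $2.56$. Then each angle exceeds
$\pi/3-0.372$. If $\theta_b,\theta_c\le\pi/2$, then
\[
 W:=D\Bigl(\frac\pi2-\theta_b\Bigr)+D\Bigl(\frac\pi2-\theta_c\Bigr)
   +2D\Bigl(\frac\pi2-\frac{\theta_x}2\Bigr)
\]
is at most $0.31978+2\kappa(\rho_b-1)+2\kappa(\rho_c-1)+0.08\,(s-1)$.
\end{lemma}

\begin{proof}
Consider an angle $\theta=\pi/3-\zeta$ between sides $\rho$ and $\rho'$, and
put $\Sigma:=\rho+\rho'-2<0.56$. Then
\[
 2\cos\theta\le\frac{\rho^2+\rho'^2-1}{\rho\rho'}\le1+\Sigma,
\]
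the second inequality being equivalent to
$\rho\rho'-1\le\rho^2(\rho'-1)+\rho'^2(\rho-1)$. So
$\zeta\le\arcsin\frac{1+\Sigma}2-\frac\pi6$. As in the previous proof, we
bound the Taylor remainder of $\arcsin$ by evaluating at the endpoint
$\Sigma=0.56$, and obtain
\begin{equation}\label{eq:zeta}
 \zeta\le0.578\,\Sigma+0.153\,\Sigma^2\le0.664\,\Sigma<0.372 .
\end{equation}

For $0\le\zeta\le0.372$ we have
\[
 D\bigl(\tfrac\pi6+\zeta\bigr)-D\bigl(\tfrac\pi6\bigr)\le0.126\,\zeta,\qquad
 2D\bigl(\tfrac\pi3+\tfrac\zeta2\bigr)-2D\bigl(\tfrac\pi3\bigr)
 \le0.307\,\zeta+0.77\,\zeta^2 .
\]
The first holds because $D$ is convex and $D(\pi/6+0.372)<0.0855$. For the
second, call the left side $f(\zeta)$, and define $\zeta_*$ by
$\cos(\pi/3+\zeta_*/2)=0.36$. For $\zeta\ge\zeta_*$ we have
$f(\zeta)<\zeta-0.158$, and $0.77\zeta^2-0.693\zeta+0.158$ has no real roots.
On $[0,\zeta_*]$ the derivative $f'$ is convex, with $f'(0)<0.307$. So
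$(f(\zeta)-0.307\zeta)/\zeta^2$ is increasing there, and the inequality
follows from the case $\zeta=\zeta_*$.

For negative $\zeta$, both left sides are at most $0.067\,\zeta$, since
$D'\ge D'(0)>0.067$. The three numbers $\zeta_b,\zeta_c,\zeta_x$ add up to
zero, so we may subtract $0.067$ times their sum. Writing
$\zeta^+:=\max(\zeta,0)$, we get
\[
 W\le2D\bigl(\tfrac\pi6\bigr)+2D\bigl(\tfrac\pi3\bigr)
 +0.059\,(\zeta_b^++\zeta_c^+)+0.24\,\zeta_x^++0.77\,(\zeta_x^+)^2 .
\]
Now let $\Sigma=\rho_b+\rho_c-2$. By \eqref{eq:values} and~\eqref{eq:zeta},
\[
 W\le0.31978+0.178\,\Sigma+0.38\,\Sigma^2+0.08\,(s-1).
\]
Since $\Sigma^2\le2(\rho_b-1)^2+2(\rho_c-1)^2$, the lemma follows.
\end{proof}

\section{The Ropelength of Nontrivial Knots}

\begin{theorem}\label{thm:main}
Every nontrivial knot has ropelength more than $32.4$.
\end{theorem}

\begin{proof}
Suppose $L\le16.2$. Take $x$ and $y$ from Proposition~\ref{prop:bisector},
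and use the notation of Lemma~\ref{lem:shape}, which applies
by~\eqref{eq:apriori}. These two points cut $O$ and $M$ into four
\emph{arms}. We regard each arm as running from a \emph{root} to a
\emph{tip}, and measure its angular length from a \emph{center}:
\[
\begin{array}{c|cccc}
 \text{arm}&\gamma_{xa}&\gamma_{yb}&\gamma_{dx}&\gamma_{cy}\\ \hline
 \text{root}&x&b&x&c\\
 \text{tip}&a&y&d&y\\
 \text{center}&b&x&c&x\\
 \psi&\pi-\theta_b&\pi-\theta_x/2&\pi-\theta_c&\pi-\theta_x/2
\end{array}
\]
The \emph{axis} of an arm is the line through its root and center. The
\emph{polar angle} of a point is the angle, at the center, between that point
and the root. The last row gives the polar angle $\psi$ of the tip; these
four angles add up to~$3\pi$.

We call the first two arms \emph{partners}, and likewise the last two.
Partners have the same axis. Their tips lie in the plane of the triangle, on
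the side of the axis away from the third vertex, so the dihedral angle
between the tips is zero. One partner lies in $O$ and the other in~$M$, so
they stay at least unit distance apart.

On each arm let $N$ and $P$ be the first points with polar angles $\pi/6$
and~$\pi/2$. Let $R$ be the distance from the center to~$P$, and let $R_*$ be
the larger of the distances from the center to the root and to~$N$.
By~\eqref{eq:apriori}, all these distances lie in $[1,1.46]$. Thus
Lemma~\ref{lem:strut} applies to the point $P$ of any arm and the point $N$
of its partner.

\smallskip
\emph{Case 1: $\theta_b,\theta_c\le\pi/2$.}
Then $N$ and $P$ exist on all four arms. By Lemma~\ref{lem:sphere}, an arm
with tip $Q$ has angular length at least
\[
 \psi+0.18\,\chi(N,P)+0.36\,\chi(P,Q)-D_{0.18}(\pi/3)-D(\psi-\pi/2).
\]
Marking the points of the partner with primes, we have
$\chi(N,P')\le\chi(N,P)+\chi(P,Q)+\chi(P',Q')$. The arcs $\gamma_{ac}$ and
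$\gamma_{bd}$ have angular length at least $\pi$, seen from $b$ and $c$
respectively. So the total $\Theta$ of the six angular lengths satisfies
\begin{equation}\label{eq:angular}
 \Theta\ge5\pi+\sum_{\text{arms}}0.18\,\chi(N,P')-4D_{0.18}(\pi/3)-W .
\end{equation}

Next we use Lemma~\ref{lem:radial}(b) to bound the excess of length over
angular length. From the root of an arm to~$P$, the excess is at least
$F(R_*)+G(R)$. If $R_*$ is the distance to the root, this follows by taking
$\tau_0=\pi/3$ and $\tau_1=\pi/6$. Otherwise we cut at~$N$. The first piece
has excess at least $G(R_*)$, the second has excess at least $G(R_*)+G(R)$,
and $2G\ge F$.

Three pieces of $K$ remain. The one from the point $P$ of $\gamma_{xa}$
through $a$ to $c$ has angular length at least $\pi$, hence excess at least
$G(R)+F(s)$. The same holds for the piece from $b$ through $d$ to the point
$P$ of~$\gamma_{dx}$. The piece of $M$ between its two points $P$ has angular
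length at least $\pi-\theta_x=\theta_b+\theta_c>\pi/3$, so it contributes
$G(R)$ for each of its ends. Altogether,
\begin{equation}\label{eq:excess}
 L\ge\Theta+\sum_{\text{arms}}\bigl(F(R_*)+2G(R)\bigr)+2F(s).
\end{equation}

Combine \eqref{eq:angular} and \eqref{eq:excess}, and apply
Lemma~\ref{lem:strut} to the four pairs $(P',N)$. This gives
\[
 L\ge5\pi+4\,(0.23159-0.02854)+2\kappa(\rho_b-1)+2\kappa(\rho_c-1)+2F(s)-W .
\]
Taking $\sin\sigma=0.04$ in the definition of $F$ shows that
$2F(s)\ge0.08\,(s-1)-0.00004$. So by Lemma~\ref{lem:shape},
\[
 L\ge5\pi+0.8122-0.31978-0.00004=5\pi+0.49238>16.2003,
\]
a contradiction.

\smallskip
\emph{Case 2: one of $\theta_b,\theta_c$ is obtuse.}
By symmetry we may assume $\theta_b>\pi/2$, so that $\rho_c>\sqrt2$. We use
only the point $N$ of $\gamma_{xa}$ and the point $P$ of its
partner~$\gamma_{yb}$. Both exist, because
$\pi-\theta_b=\theta_c+\theta_x>\pi/6$ and $\pi-\theta_x/2>\pi/2$.

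On the sphere of directions at $b$, prolong $\gamma_{xa}$ along a meridian
circle from $a$ to the equator, which adds $\pi/2-\psi$ to its angular
length. Lemma~\ref{lem:sphere} then shows that $\gamma_{xa}$ has angular
length at least $\psi+0.18\,\chi(N,a)-0.02854$. For $\gamma_{yb}$ we have
$\omega:=\psi-\pi/2<\pi/3+0.186$, so
$D_{0.18}(\omega)\le0.18^2\tan\omega<0.0924$. Its angular length is thus at
least $\psi+0.18\,\chi(P,y)-0.0924$. Hence
\[ \Theta\ge5\pi+0.18\,\chi(N,P)-0.121 . \]

Now we apply Lemma~\ref{lem:radial}(b) to the three arcs of the linked
triangle. The arc $\gamma_{xc}$, cut at $N$ if necessary, has excess at least
$F(R_*)$. The arc $M$, cut at~$P$, has excess at least $F(\rho_c)+2G(R)$. The
arc $\gamma_{bx}$ has excess at least $F(\rho_c)$. By Lemma~\ref{lem:strut},
\[
 L\ge5\pi+2F(\sqrt2)+0.23159-0.121>16.24,
\]
again a contradiction.
\end{proof}

We can now combine our two theorems with the published, computer-assisted
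upper bound of $32.75$ for the trefoil~\cite{BPPR,ACPR}, and with the
existence of minimizers~\cite{CKS}.

\begin{corollary}\label{cor:main}
The minimum ropelength of a nontrivial knot lies between $32.4$ and $32.75$,
and is attained only by trefoils. For every other nontrivial knot type, the
minimum ropelength is more than $34.1$. \qed
\end{corollary}

\section{Further Directions}

The exact ropelength of the trefoil remains unknown, and our argument is not
designed to be sharp. Beyond the balls about $b$, $c$ and $x$, the final
estimate keeps just four pairs of points apart. It charges nothing for the
interaction of $\gamma_{ac}$ with $\gamma_{bd}$, and it allows corners where
the arms meet. Accounting for more contacts should narrow the remaining gap
of $0.35$, but closing it would seem to require a description of the tight
trefoil itself.

There is much more room in Theorem~\ref{thm:trefoil}. Our proof needs each
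arc of the linked triangle to stay within distance $2$ of its vertex, and
Proposition~\ref{prop:triangle} guarantees this only up to ropelength
$10\pi+4F(2)\approx34.16$. The computations of~\cite{ACPR} suggest the
following.

\begin{conjecture}
A nontrivial knot of ropelength less than $42$ is a trefoil, and the
figure-eight is the second shortest nontrivial knot type.
\end{conjecture}

\end{document}
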